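\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem*{question}{Question}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Ann}{\mathrm{Ann}}

\title{Algebraically primitive invariant subvarieties of rank at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an algebraically primitive invariant subvariety of translation surfaces with rank at least two is, up to marked points, a component of a stratum, a hyperelliptic locus, or the genus four locus of Eskin-McMullen-Mukamel-Wright. In particular, its field of definition never has degree three or more.
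\end{abstract}

\section{Introduction}

Orbit closures for the action of $\mathrm{GL}(2,\bR)$ on a stratum of translation surfaces are cut out by real linear equations in period coordinates \cite{EM,EMM} and are algebraic varieties \cite{Filip}. They are called \emph{invariant subvarieties}. Let $\cM$ be one, let $(X,\omega)\in\cM$ have genus $g$, and let $\Sigma$ be the set of zeros and marked points. The tangent space $T$ of $\cM$ is a subspace of $H^1(X,\Sigma;\bC)$. Its image $V$ in $H^1(X;\bC)$ is symplectic \cite{AEM}, and $\frac12\dim V$ is the \emph{rank} of $\cM$. The kernel of $T\to V$ consists of the \emph{rel vectors}, and its dimension is the \emph{rel} of $\cM$.

The \emph{field of definition} $K$ is the smallest field over which the linear equations can be written. It is a totally real number field, say of degree $d$, and the $d$ Galois conjugates $V^\sigma$ are independent and symplectically orthogonal \cite{WrightField,FilipKZ}. Therefore $d\cdot\rank(\cM)\le g$. When this is an equality, so that $H^1(X;\bC)=\bigoplus_\sigma V^\sigma$, one says that $\cM$ is \emph{algebraically primitive}.

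In rank at least two, these subvarieties have been classified for two values of $d$, up to marked points. For $d=1$, Mirzakhani-Wright \cite[Theorem 1.1]{MWFull} showed that they are components of strata and hyperelliptic loci. For $d=2$, Apisa-Aulicino \cite[Theorem 1.1]{AA} showed that the only one is the \emph{$(1,1,1,7)$-locus} of Eskin-McMullen-Mukamel-Wright \cite{EMMW}, which lies in $\cH(6)$ and is defined over $\bQ(\sqrt5)$. They raised the problem of higher degrees and singled out the cubic case. We settle all degrees.

\begin{theorem}\label{T:main}
Let $\cM$ be an algebraically primitive invariant subvariety of rank at least two. After forgetting marked points, $\cM$ is a connected component of a stratum, a hyperelliptic locus, or the $(1,1,1,7)$-locus.
\end{theorem}

\begin{corollary}
If an invariant subvariety $\cM$ has rank at least two and $d\ge3$, then $g>d\cdot\rank(\cM)$. In particular, in genus at most six every invariant subvariety of rank at least two has rational or quadratic field of definition.
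\end{corollary}

\vspace{.25cm}
\noindent\textbf{Outline of the Proof of Theorem \ref{T:main} and Future Directions.}
\vspace{.25cm}

\noindent Section \ref{S:Boundary} shows that $K$ is generated by the fields of certain algebraically primitive subvarieties in the boundary of $\cM$. In Section \ref{S:Reduction} this reduces Theorem \ref{T:main} to the two known cases and the following statement.

\begin{theorem}\label{T:tool}
An algebraically primitive invariant subvariety of rank two and rel zero has a field of definition of degree at most two.
\end{theorem}

To prove it, we collapse a set $R$ of parallel saddle connections and reach a boundary of rank one and rel one. Section \ref{S:Speeds} computes the rel vector of this boundary from $R$ and shows that it is an eigenvector of the Laplacians of two forests. Section \ref{S:Structure} determines the shape of those forests. In Section \ref{S:Final} we rotate $R$ and reinsert it in every possible way. This produces a family of linear identities, and a Fourier transform of them shows that all zeros on the boundary are simple. Two configurations survive, and both are excluded by hand.

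The route proposed in \cite{AA} is to classify all cylinder rigid algebraically primitive subvarieties of rank one and rel one. We do not do this. We only study those that bound a subvariety of rank two, and our results say nothing about the remaining rank one problem.

\begin{question}
Is every algebraically primitive invariant subvariety with $d\ge3$ a Teichm\"uller curve after forgetting marked points?
\end{question}

\subsubsection*{Connection to previous work.}
Eskin-Filip-Wright \cite{EFW} proved finiteness of algebraically primitive subvarieties in each genus greater than two. Apisa-Wright \cite{AWHigh} classified subvarieties of rank at least $\frac g2+1$. Recent work in higher rank includes Saldin-Yang \cite{SY} on $\cH(6)$ and the inequalities between rank and rel of Yang \cite{Yang}. In rank one, see Ygouf \cite{Ygouf} for genus three and Lee \cite{Lee1,Lee2} for Teichm\"uller curves in hyperelliptic components.

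Several of our tools are borrowed. Proposition \ref{P:boundary} adapts \cite[Section 2]{AA} to a different kind of degeneration, and Lemma \ref{L:forest} plays the role of \cite[Lemma 5.1]{AA}. The splitting of cylinders into two classes in Lemma \ref{L:split} is a case of Apisa's cylinder rigidity \cite{Apisa}, and crossing a wall is the overcollapse used in \cite{AWHigh,AA}. Rotating a collapsed subsurface is the flat form of changing a prong matching \cite{BCGGM}. Lemma \ref{L:speed} is a monodromy argument of the type used in \cite{Ben,BDG}.

\section{Collapsing horizontal saddle connections}\label{S:Boundary}

From now on $\cM$ is algebraically primitive of rank at least two. We write $X$ for $(X,\omega)$ and $X+v$ for the surface whose periods differ from those of $X$ by $v$. Points of $\Sigma$ are called \emph{special}. Parallel cylinders are \emph{equivalent} if they stay parallel on all nearby surfaces in $\cM$. The \emph{standard shear} of a set of horizontal cylinders with heights $h_i$ and core curves $\gamma_i$ is $\sum h_i\gamma_i^*$, where $*$ denotes Poincar\'e duality. We use the following results.

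\begin{itemize}
\item[(K1)] Every invariant subvariety contains a horizontally periodic surface \cite{SW}.
\item[(K2)] The standard shear of an equivalence class lies in $T$ \cite{WrightCyl}. If the rel is zero, it spans the cylinder deformations in $T$ supported on that class, and the moduli in the class have rational ratios \cite[Theorem 1.5, Corollary 1.6]{MWBoundary}.
\item[(K3)] The finite area boundary of $\cM$ in a stratum of possibly disconnected surfaces is a finite union of invariant subvarieties of smaller dimension. The piece reached by a degeneration has as its tangent space the annihilator in $T$ of the vanishing cycles \cite{MWBoundary}, \cite[Theorem 1.2]{CW}.
\item[(K4)] Suppose that an invariant subvariety of a product of strata is \emph{prime}, i.e., is not itself a product. Then the closure of its projection to each factor is an invariant subvariety, and locally the absolute periods of any one component determine those of the others \cite[Theorem 1.3]{CW}.
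\end{itemize}

The first lemma holds in every rank.

\begin{lemma}\label{L:AP}
A class in $H_1(X;\bQ)$ on which $V$ vanishes is zero. Let $W\subseteq H_1(X;\bQ)$ be a subspace whose elements are proportional as functionals on $V$. Then $W$ is isotropic and $\dim W\le d$, with equality if $W^*\otimes\bC$ meets $V$ nontrivially.
\end{lemma}
\begin{proof}
If $V$ annihilates a rational class, then so does every $V^\sigma$. For the second claim, the components in $V$ of the elements of $W^*$ lie on one line $\ell$ defined over $K$. So $W^*$ lies in $\bigoplus_\sigma\ell^\sigma$, which is isotropic of dimension $d$. A rational subspace that contains $\ell$ contains every $\ell^\sigma$.
\end{proof}

The \emph{twist space} of a horizontally periodic surface is the space of real tangent vectors that vanish on all horizontal saddle connections. It contains the standard shear of the whole surface. If it is one-dimensional, we call the surface a \emph{wall}.

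\begin{lemma}\label{L:wall}
Walls exist. On a wall, all horizontal cylinders are equivalent. Their circumferences span a $d$-dimensional space over $\bQ$, and the ratios of these circumferences generate $K$.
\end{lemma}
\begin{proof}
Take a horizontally periodic surface in $\cM$ with as few horizontal cylinders as possible, and shear it so that it has no vertical saddle connection. If it is not a wall, an imaginary multiple of a twist vector sends some, but not all, of the heights to zero. The vertical foliation does not change, so the limit lies in the same stratum. This contradicts minimality. The other claims follow from (K2) and Lemma \ref{L:AP}, applied to the span of the core curves.
\end{proof}

Fix a wall $X$. Adding real tangent vectors that vanish on the core curves changes the lengths of the horizontal saddle connections, and the surface stays in $\cM$ while they are positive. The length vectors obtained in this way form a bounded convex polytope $\Pi$ of dimension $\dim\cM-2$.

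We identify a facet of $\Pi$ with the set $R$ of saddle connections whose lengths vanish on it. As functionals on $T$, the elements of $R$ are all multiples of one of them, $\beta$. Collapsing $R$ gives a possibly disconnected surface $X'$ with the same horizontal cylinders. By (K3), it lies in a boundary subvariety $\cM'$ with tangent space $\ker\beta\subset T$. Let $X_\nu$ be the components of $X'$, and let $\cM_\nu$ be the closures of the projections of $\cM'$.

\begin{proposition}\label{P:boundary}
Each $\cM_\nu$ is an algebraically primitive invariant subvariety. If some rel vector is nonzero on $\beta$, then $\rank(\cM_\nu)=\rank(\cM)$. Otherwise $\rank(\cM_\nu)=\rank(\cM)-1$, the closed cycles in $R$ span a $d$-dimensional subspace of $H_1(X;\bQ)$, and $X'$ has total genus $g-d$.
\end{proposition}
\begin{proof}
Since $X$ is a wall, one cannot shear only some of the components of $X'$ and stay in $\cM'$. So $\cM'$ is prime. Let $V'$ be the image of its tangent space in $H^1(X')$. By (K4), $V'$ projects isomorphically onto the corresponding space for each $\cM_\nu$. In particular, $\dim V'$ is even.

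Let $W\subseteq H_1(X;\bQ)$ be spanned by the closed cycles in $R$. It is isotropic by Lemma \ref{L:AP}. Hence a regular neighborhood of $R$ is planar, and $H^1(X')=\Ann(W)/W^*$.

Suppose that a rel vector is nonzero on $\beta$. An element of $W$ is a multiple of $\beta$ on $T$ and vanishes on rel vectors, so it vanishes on $T$. Thus $W=0$ and $V'=V$.

Otherwise $\beta$ is a nonzero functional on $V$, and $V'$ is the image of its kernel, which has odd dimension. So $W^*\otimes\bC$ meets this kernel, necessarily in a line. Therefore $\dim W=d$ and $\dim V'=\dim V-2$. By a dimension count, the conjugates of the kernel span $\Ann(W)$.

In both cases the conjugates of $V'$ span $H^1(X')$. Projecting to $H^1(X_\nu)$ shows that $\cM_\nu$ is algebraically primitive.
\end{proof}

\begin{lemma}\label{L:generate}
The field $K$ is generated by the fields of definition of the $\cM_\nu$, as $R$ ranges over the facets of $\Pi$. If $\cM$ has positive rel, it suffices to use the facets for which $\rank(\cM_\nu)=\rank(\cM)$.
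\end{lemma}
\begin{proof}
The field of each $\cM_\nu$ lies in $K$ by (K3). Choose a generic line through $\Pi$. If the rel is positive, choose it in the direction of a real rel vector. This is possible because a nonzero rel vector vanishes on the core curves and is not in the twist space. The line meets the boundary of $\Pi$ in two facets, and in the case of positive rel both preserve the rank.

A horizontal saddle connection cannot belong to both facets. Collapsing one that does not contain it leaves the two adjacent cylinders on the same component $X_\nu$. Their ratio of circumferences is constant on $\cM_\nu$, so it lies in the field of $\cM_\nu$. Since $X$ is connected, Lemma \ref{L:wall} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{T:main} assuming Theorem \ref{T:tool}}\label{S:Reduction}

\begin{proof}[Proof of Theorem \ref{T:main} given Theorem \ref{T:tool}]
We show that $K\subseteq\bQ(\sqrt5)$ by induction on $\dim\cM$. If $\cM$ has rank two and rel zero, then $d\le2$ by Theorem \ref{T:tool}, and the claim follows from \cite[Theorem 1.1]{AA}.

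Otherwise $\cM$ has positive rel or rank at least three. By Proposition \ref{P:boundary} and Lemma \ref{L:generate}, $K$ is generated by the fields of algebraically primitive subvarieties of smaller dimension and rank at least two. These fields lie in $\bQ(\sqrt5)$ by induction.

So $d\le2$, and the classifications in \cite{MWFull} and \cite{AA} apply.
\end{proof}

\section{The rel vector on the boundary}\label{S:Speeds}

For the rest of the paper, $\cM$ has rank two and rel zero. Fix a facet $R$ of a wall. By Proposition \ref{P:boundary}, $X'$ has total genus $d$ and each $\cM_\nu$ has rank one. The genus $d_\nu$ of $X_\nu$ is therefore the degree of the field of $\cM_\nu$. The subvariety $\cM'$ has dimension three and rel one. Choose a real $\xi\in T$ with $\xi(\beta)=1$. For small $t>0$, the surface $X'+t\xi\in\cM$ is $X'$ with $R$ reinserted.

\subsection*{Rotating the collapsed saddle connections}

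Let $2\pi w_j$ be the cone angle of a special point $j$ of $X'$. Each boundary curve of a regular neighborhood of $R$ becomes such a point $j$. We denote the curve by $\delta_j$.

The $2w_j$ horizontal prongs at $j$ correspond to the horizontal rays that leave $R$ across $\delta_j$. Number them counterclockwise by $\bZ/2w_j$, with even numbers pointing right. Between rays $u$ and $u+1$, the curve $\delta_j$ follows a horizontal path in $R$, which may be trivial. Let $f_j(u)\ge0$ be the length of this path as measured by $\xi$. Put
\[
D_j=\xi(\delta_j)=\sum_{u\in\bZ/2w_j}(-1)^{u+1}f_j(u).
\]
If $j$ does not come from $R$, put $f_j=0$ and $D_j=0$.

When $t$ is small, the path $\theta\mapsto X'+te^{-i\theta}\xi$ can be followed in $\cM$ over any prescribed bounded range of $\theta$. Indeed, $R$ rotates rigidly and the rest of the surface changes by $O(t)$, so the only short saddle connections are those of $R$, and their lengths are constant.

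At $\theta=n\pi$ we obtain a horizontally periodic surface $X^{(n)}$, on which prong $u$ at $j$ is joined to ray $u+n$. Let $e$ be a horizontal saddle connection of $X'$, running rightward from prong $s$ at $j$ to prong $s'$ at $k$. Let $e_n$ be the corresponding saddle connection of $X^{(n)}$. When $n$ increases by one, each endpoint of $e_n$ slides from one ray to the next. Since $s$ is even and $s'$ is odd,
\begin{equation}\label{E:slide}
\xi(e_{n+1})-\xi(e_n)=(-1)^n\bigl(f_j(s+n)+f_k(s'+n)\bigr).
\end{equation}

Define the \emph{speed} of $j$ to be $r_j=D_j/w_j$. Let $r$ be the relative class on $X'$ that takes the value $r_k-r_j$ on every path from $j$ to $k$.

\begin{lemma}\label{L:speed}
The class $r$ is tangent to $\cM'$.
\end{lemma}
\begin{proof}
Let $L$ be a common multiple of the $w_j$. After $2L$ half turns every prong is joined to its original ray, and a path ending at $j$ has been lengthened by $L/w_j$ copies of $\delta_j$. So $X^{(2Ln)}$ is the surface $X'+t(\xi+nLr)$ in the original period chart.

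By linearity, $\cM$ contains $X''+t(\xi+nLr)$ for all $X''\in\cM'$ near $X'$, as long as $t$ and $tn$ are small. Let $n\to\infty$ with $tn$ fixed. We find that $X''+\varepsilon r$ lies in the boundary of $\cM$ for all small $\varepsilon>0$. The boundary has dimension at most three by (K3), so $r$ is tangent to $\cM'$.
\end{proof}

A \emph{group} is the set of points of one component $X_\nu$ that come from one component of $R$, provided that this set has at least two elements. Points in groups are \emph{moving}, and the other special points are \emph{still}.

\begin{lemma}\label{L:relations}
Still points have speed zero. The speeds on $X_\nu$ span a $d_\nu$-dimensional space over $\bQ$. A rational relation $\sum\alpha_jr_j=0$ holds among them if and only if $\alpha_j/w_j$ is constant on each group.
\end{lemma}
\begin{proof}
The curves $\delta_j$ span the $d$-dimensional space of Proposition \ref{P:boundary}, and $\xi$ is injective on that space by Lemma \ref{L:AP}. So the $D_j$ span a $d$-dimensional space, and they satisfy the same rational relations as the $\delta_j$. These relations are generated by the sums over each component of $R$ and over each component of $X'$.

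In particular, $\sum w_jr_j=0$ on $X_\nu$, so the speeds there lie in the span of their differences. The differences are the values of a rel vector of $\cM_\nu$, which has rel at most one. Hence they span a space of dimension at most $d_\nu$. Since $\sum d_\nu=d$, equality holds, and the spans for different $\nu$ are independent.

The relation given by a component of $R$ therefore splits into one relation on each $X_\nu$. All the claims follow.
\end{proof}

Thus $r$ spans the rel of $\cM'$. On each $X_\nu$, the moving points have distinct nonzero speeds, and two of these speeds have a rational ratio only if the two points form a group. If $U_G$ is the $\bQ$-span of the speeds in a group $G$, then $\dim U_G=|G|-1$ and the spaces $U_G$ are independent.

For example, on the golden eigenform locus with a golden point marked \cite[Section 4]{AA}, there is one group. It has $w=(1,2,2)$, and its speeds are proportional to $(2,\phi^{-1},-\phi)$, where $\phi$ is the golden ratio.

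\subsection*{Two forests}

We now move in $\cM'$ along paths that start at $X'$. Along any such path, $R$ can be reinserted horizontally by adding $t\xi$. On a horizontally periodic surface in $\cM'$, the real tangent vectors that vanish on the core curves are spanned by $r$ and the standard shear. So either the surface is a wall of $\cM'$, or no horizontal saddle connection joins points of different speeds. In the second case we call the surface \emph{split}.

A split surface has a graph $\Gamma$, whose vertices are the components of the union of the horizontal saddle connections and whose edges are the horizontal cylinders. Write $\lambda_e$ for the circumference of $e$. Each vertex $v$ has a speed $r_v$, and we let $w_v=\sum_{j\in v}w_j$. A moving point is the only special point in its vertex. The other vertices are called still.

\begin{lemma}\label{L:split}
The horizontal cylinders of a split surface form two classes $A$ and $B$. Speed increases upward across each cylinder of $A$ and decreases upward across each cylinder of $B$. There is a constant $\Phi>0$ such that, at every vertex $v$,
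\begin{equation}\label{E:flux}
\sum_{\substack{e\in A\\ \text{below }v}}\lambda_e-\sum_{\substack{e\in A\\ \text{above }v}}\lambda_e
=\sum_{\substack{e\in B\\ \text{above }v}}\lambda_e-\sum_{\substack{e\in B\\ \text{below }v}}\lambda_e
=\Phi w_vr_v.
\end{equation}
There are positive rational numbers $c_e$ and a constant $\mu_A>0$ such that
\begin{equation}\label{E:eigen}
\sum_{e=vv'\in A}c_e(r_v-r_{v'})=\mu_Aw_vr_v
\end{equation}
at every vertex $v$. Adding $x$ times the part of $r$ supported on $A$ is a deformation in $\cM'$ that is periodic in $x$, with period $\Phi/\mu_A$. The same statements hold for $B$, with a constant $\mu_B$.
\end{lemma}
\begin{proof}
Reinsert $R$. The twist space is still two-dimensional. By (K2), there are exactly two equivalence classes, and their standard shears span the twist space. So $r$ is a combination of these shears. The two coefficients have opposite signs, since $r$ is trivial in $H^1(X')$ and hence pairs to zero with $\mathrm{Re}\,\omega$. This defines $A$ and $B$. It also shows that, within each class, the heights are proportional to the differences of speeds.

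As functionals on $T$, the core curves of $A$ are $\lambda_e\gamma_A$ and those of $B$ are $\lambda_e\gamma_B$, for some $\gamma_A\ne\gamma_B$. These two functionals agree on $\ker\beta$, so $\xi(\gamma_A)\ne\xi(\gamma_B)$.

The first equality in \eqref{E:flux} says that the total circumferences above and below $v$ agree. The core curves above $v$, minus those below, are homologous to $\pm\sum_{j\in v}\delta_j$, with a sign independent of $v$. Evaluating $\xi$ on this relation gives the second equality. Looking at a fastest vertex shows that $\Phi>0$.

The moduli in $A$ have rational ratios by (K2). So we can write $\lambda_e=x_Ac_e|r_v-r_{v'}|$ for $e=vv'\in A$, with $x_A>0$ and every $1/c_e$ a positive integer. Then \eqref{E:flux} becomes \eqref{E:eigen} with $\mu_A=\Phi/x_A$. Twisting by $x_A$ performs $1/c_e$ Dehn twists in $e$.
\end{proof}

Replacing $r$ by $-r$ exchanges the roles of the two classes. The constants $\mu_A$ and $\mu_B$ are defined up to rational factors and are the same on all components of the surface. Put $F_A=\bQ(\mu_A)$ and $F_B=\bQ(\mu_B)$.

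We regard $A$ and $B$ as subgraphs of $\Gamma$ containing all the vertices. A \emph{branch} of $A$ is a component of the graph obtained from $A$ by deleting the still vertices. The next lemma concerns a single component $X_\nu$, and it also holds with $A$ and $B$ exchanged.

\begin{lemma}\label{L:trees}\leavevmode
\begin{enumerate}
\item[(a)] The graph $A$ is a forest, and the complement of the core curves of $B$ is planar. A moving point $j$ meets $w_j+1$ edges of $\Gamma$, including at least one from each class.
\item[(b)] Each group lies in a single component of $A$. Two distinct groups, or a group and a still vertex, never share both their component of $A$ and their component of $B$. Some component of $A$ or of $B$ contains exactly one group.
\item[(c)] Let $G$ be a group, and let $O$ be another group or a still vertex. The sum of the $c_e$ over the edges of $A$ from $j\in G$ to $O$ is proportional to $w_j$. In particular, if one point of $G$ is adjacent to $O$ in $A$, then all of them are.
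\item[(d)] The $\bQ$-span of the speeds on a branch of $A$ is a one-dimensional vector space over $F_A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{E:flux} and Lemma \ref{L:relations}, the circumferences in $B$ span a space of dimension at least $d_\nu$. So the core curves of $B$ span a Lagrangian subspace, and their complement is planar. It follows that $\Gamma$ and $\Gamma/A$ both have first Betti number $d_\nu$, so $A$ is a forest. A moving point is a planar ribbon graph with one vertex and $w_j$ loops, so it has $w_j+1$ boundary circles. Both classes occur by \eqref{E:flux}.

(b) Summing \eqref{E:eigen} over a component of $A$ gives $\sum w_jr_j=0$ there. By Lemma \ref{L:relations}, the component contains every group that it meets.

Suppose that there are $m$ groups and $m_0$ still vertices. Then $\Gamma$ has $N=d_\nu+m+m_0$ vertices and $N+d_\nu-1$ edges. So the two forests have $m+m_0+1$ components in total. Form the bipartite graph on these components that has one edge for each group and each still vertex. It is connected, so it is a tree, and the second claim follows. The third follows by taking a leaf of the subforest formed by the edges that correspond to groups.

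(c) Sum \eqref{E:eigen} over $O$. The right side becomes zero. Now apply Lemma \ref{L:relations} to the coefficients of the points of $G$.

(d) Choose a root of the branch and work inward from the leaves. Equation \eqref{E:eigen} shows that the ratio of the speeds of a point and its parent lies in $F_A$. The same equation shows that the span is invariant under multiplication by $\mu_A$.
\end{proof}

\subsection*{Crossing a wall}

Shear a split surface so that it has no vertical saddle connection, and collapse $A$. The result is a wall $Y$ of $\cM'$ whose cylinders are those of $B$. We call their boundary circles \emph{faces}.

Conversely, let $Y$ be any wall of $\cM'$. For small $\varepsilon>0$, the surfaces $Y\pm i\varepsilon r$ are split, and we call them the two \emph{sides} of $Y$. On each side, the cylinders of $Y$ form one class. The other class consists of thin cylinders, which open up along the horizontal graph of $Y$. The components of the thin class correspond to the components of this graph, so they contain the same special points on both sides.

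On the negative side we use $-r$ in place of $r$ in Lemma \ref{L:split}. With this convention the thin class is always $A$. On the positive side, the bottom face of a cylinder is attached in $\Gamma$ to its fastest special point, and the top face is attached to its slowest. On the negative side, the roles of fastest and slowest are reversed.

The real deformation $Y+xr$ is defined on a bounded interval. At each end of it, a set $P$ of horizontal saddle connections collapses. We can rotate $P$ just as we rotated $R$, using $\pm r$ in place of $\xi$. This gives a sequence of walls of $\cM'$. The surfaces between two consecutive walls are split, and both walls arise from them by collapsing the thin class.

\section{Boundary components of genus at least two}\label{S:Structure}

This section proves the following.

\begin{proposition}\label{P:structure}
Suppose that some component of $X'$ has genus at least two. Then there are no still points, and on every split surface $\mu_A$ and $\mu_B$ are irrational. Name the classes so that $q=[F_A:\bQ]\le[F_B:\bQ]$. Then the components of $A$ are the groups, each group has $q+1\ge3$ points, and $B$ is connected on each component of the surface.
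\end{proposition}

In the lemmas below we work on one component $X_\nu$. Each lemma also holds with $A$ and $B$ exchanged.

\begin{lemma}\label{L:dichotomy}
If $\mu_A$ is rational, then each moving point meets exactly one edge of $A$. This edge leads either to a still vertex or to the other point of a group of size two. Consequently, the circumferences in $A$ are the numbers $\Phi w_j|r_j|$, where $j$ is a moving endpoint of the cylinder.

If $\mu_A$ is irrational, then a component of $A$ that contains exactly one group consists of that group alone, and the group has $[F_A:\bQ]+1\ge3$ points.
\end{lemma}
\begin{proof}
If $\mu_A$ is rational, Lemma \ref{L:trees}(d) shows that each branch is a point or a group of size two. By Lemma \ref{L:trees}(c), a second edge at a moving point would then create a cycle in $A$. The formula for the circumferences is \eqref{E:flux}.

For the second claim, note that no edge joins two still vertices. If the component contained a still vertex, then some still vertex would be adjacent to every point of the group. There would be no edges inside the group, so the branches would be single points and $\mu_A$ would be rational. Hence the group is a branch, and Lemma \ref{L:trees}(d) gives its size.
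\end{proof}

\begin{lemma}\label{L:leaf}
Suppose that a group $G$ is a component of $A$ and that each of its points meets exactly one edge of $B$. Then $|G|=2$.
\end{lemma}
\begin{proof}
Collapse $A$. The component of the horizontal graph that contains $G$ has $|G|$ faces. By \eqref{E:flux}, the face originally attached to $j$ has length $\Phi w_j|r_j|$, and it is a bottom face exactly when $r_j>0$.

On the other side of the wall, each point of $G$ is attached to at least one of these faces, and hence to exactly one. The face attached to $k$ has length $\Phi'w_k|r_k|$, and it is a bottom face exactly when $r_k<0$. Comparing the longest faces gives $\Phi=\Phi'$. So $w_jr_j+w_kr_k=0$ for some $j,k\in G$, and $G=\{j,k\}$ by Lemma \ref{L:relations}.
\end{proof}

\begin{lemma}\label{L:irrational}
Suppose that $\mu_A$ and $\mu_B$ are both irrational. Then there are no still points, the components of one class are the groups, and the other class is connected. Every group has at least three points.
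\end{lemma}
\begin{proof}
By Lemmas \ref{L:trees}(b) and \ref{L:dichotomy}, we may assume that some group $G$ is a component of $A$. Let $C$ be the union of the branches of $B$ that meet $G$. By Lemma \ref{L:trees}(b) and (c), $C$ is a union of groups and lies in one component of $B$. By Lemma \ref{L:trees}(d), the speeds on $C$ span $F_B\cdot U_G$. This space is invariant under $\mu_A$, because $U_G$ is.

We claim that every group $G'\subseteq C$ is a component of $A$. For $j\in G'$, the number $\mu_Ar_j$ lies in the span of the speeds on $C$. It also lies in the span of the speeds on the component of $A$ containing $G'$. By Lemma \ref{L:trees}(b), it therefore lies in $U_{G'}$.

Now \eqref{E:eigen} and Lemma \ref{L:relations} show that $j$ is adjacent in $A$ to all or none of the points of any other group. If it were adjacent to all of them, then so would be every point of $G'$, by Lemma \ref{L:trees}(c), and $A$ would contain a cycle. So the branches of $A$ that meet $G'$ lie in $G'$. If $G'$ were adjacent in $A$ to a still vertex, these branches would be single points and $\mu_A$ would be rational. This proves the claim. By Lemma \ref{L:dichotomy}, $|G'|\ge3$.

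Suppose that $C$ is adjacent in $B$ to a still vertex $v$. By Lemma \ref{L:trees}(c), the distance to $v$ in the forest $B$ is constant on each group. Let $G'\subseteq C$ be a group farthest from $v$. Each of its points has exactly one neighbor closer to $v$ and none at the same distance. A farther neighbor would be a still vertex. It would be adjacent to all of $G'$ and would create a cycle. So each point of $G'$ meets exactly one edge of $B$, which contradicts Lemma \ref{L:leaf}.

Thus no edge of $\Gamma$ leaves $C$. So $C$ contains every vertex on $X_\nu$, and the lemma follows.
\end{proof}

\begin{lemma}\label{L:rational}
If $\mu_A$ and $\mu_B$ are both rational, then $X_\nu$ has genus one.
\end{lemma}
\begin{proof}
By Lemmas \ref{L:trees}(a) and \ref{L:dichotomy}, every moving point on every component has $w_j=1$. So $r$ moves only marked points. Shear the surface so that it has no vertical saddle connection, and add $ixr$ for $x\ge0$. The underlying surface stays fixed, and the result is split for all $x$ outside a discrete set.

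At those times, each moving point $j$ lies on a closed horizontal leaf of length $\Phi|r_j|$, and every circumference has this form. The largest circumference does not change, so $\Phi$ is constant. The vertical trajectory of $j$ is dense in $X_\nu$, so all the horizontal circumferences on $X_\nu$ are equal. By \eqref{E:flux}, the speeds span a one-dimensional space, so $d_\nu=1$.
\end{proof}

\begin{lemma}\label{L:mixed}
If $X_\nu$ has genus at least two, then $\mu_A$ and $\mu_B$ are both irrational.
\end{lemma}
\begin{proof}
Suppose not. By Lemma \ref{L:rational}, we may assume that $\mu_B$ is rational and $\mu_A$ is irrational. Consider all the walls obtained by twisting and collapsing $A$, crossing the resulting wall, and repeating these steps with the thin class. All of them have the cylinders $B$.

\begin{sublemma}\label{SL:persist}
On both sides of each of these walls, $\mu_B$ is rational, $\mu_A$ is irrational, and $\Phi$ has the same value.
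\end{sublemma}
\begin{proof}
It suffices to pass from one side $(A,B)$ of a wall to the other side $(A',B')$. By Lemmas \ref{L:dichotomy} and \ref{L:leaf}, when one class is rational and the other is irrational, no component of the irrational class contains exactly one group. This applies to $A$. The components of $A'$ contain the same groups as those of $A$. So, by Lemma \ref{L:trees}(b), some component of $B'$ contains exactly one group.

Suppose that $\mu_{B'}$ is irrational. By the observation above, $\mu_{A'}$ is irrational as well. Lemma \ref{L:irrational} then says that there are no still points and no groups of size two. This contradicts Lemma \ref{L:dichotomy} for $B$.

So $\mu_{B'}$ is rational, and $\mu_{A'}$ is irrational by Lemma \ref{L:rational}. Finally, $\Phi$ does not change, because the largest circumference in $B$ is $\Phi\max_jw_j|r_j|$ on both sides.
\end{proof}

Let $z$ be the fastest point of $X_\nu$, and consider any of these walls. Every face just above $z$ is attached to $z$ on the positive side. Every face just below $z$ is attached to $z$ on the negative side. On each side, $z$ meets only one edge of $B$. So exactly two faces touch $z$, one from above and one from below, and both have length $\Phi w_zr_z$. These two faces alternate around $z$ in a planar ribbon graph, so $w_z=1$.

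Let $H$ be the component of the horizontal graph that contains $z$. Its set of faces is the same on all the walls. On the original split surface, a cylinder of $B$ with circumference $\Phi r_z$ has an endpoint at $z$ or at a point $z'$ such that $\{z,z'\}$ is a group. A still vertex joined to this group by $B$ does not lie in $H$, by Lemma \ref{L:trees}(b).

It follows that $H$ has only one bottom face of length $\Phi r_z$, and at most one top face of that length. The face below $z$ is such a top face. So $z'$ exists, and on every wall the face below $z$ is the top face $E$ that was originally attached to $z'$.

Now twist $A$ by $x$, as in Lemma \ref{L:split}, and collapse it. For $x$ outside a discrete set, the result is a wall. Let $y(x)\in\bR/\Phi r_z\bZ$ be the position of $z$ on the circle $E$, measured from a fixed occurrence of $z'$. This function is locally affine with slope $r_z-r_{z'}$.

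\begin{sublemma}
The function $y$ extends continuously to $\bR$.
\end{sublemma}
\begin{proof}
At an exceptional value of $x$, a set $P$ of horizontal saddle connections collapses. There is nothing to prove unless $z$ lies on $P$. Since $z$ is the fastest point, one of its two horizontal saddle connections is lengthening and the other is shortening. So exactly one of them belongs to $P$. Hence $z$ lies on a single boundary curve of a neighborhood of $P$, which becomes a point $o$ of the collapsed surface.

As we rotate $P$, the ray leaving $z$ is joined in turn to every prong at $o$. All the resulting walls are among those in Sublemma \ref{SL:persist}. So every face that touches $o$ is one of the two faces of $H$ of length $\Phi r_z$. By planarity, $o$ has cone angle $2\pi$, and therefore it occurs exactly once on $E$. Both one-sided limits of $y$ are the position of this occurrence.
\end{proof}

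The twist has period $\Phi/\mu_A$. Therefore $(r_z-r_{z'})\Phi/\mu_A\in\Phi r_z\bZ$. Since $r_{z'}/r_z$ is rational and different from $1$, the number $\mu_A$ is rational. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:structure}]
By Lemma \ref{L:mixed}, $\mu_A$ and $\mu_B$ are irrational, so Lemma \ref{L:irrational} applies on every component. By Lemma \ref{L:trees}(d), the connected class has a field of degree $d_\nu$, and the other class has a field of degree $|G|-1\le d_\nu$ for each group $G$. If these degrees are equal, there is only one group on $X_\nu$, and either naming works.
\end{proof}

\section{Proof of Theorem \ref{T:tool}}\label{S:Final}

Suppose that $d\ge3$. By Lemma \ref{L:generate}, we can choose $R$ so that some component of $X'$ has genus at least two. Take a split surface, name its classes as in Proposition \ref{P:structure}, and collapse $A$ to obtain a wall $Y$ of $\cM'$. Every horizontal saddle connection of $Y$ joins points of the same group.

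Let $(x_0,x_1)$ be the interval on which $Y+xr$ is defined, and let $P_i$ be the set of saddle connections that collapse at $x_i$. An edge $e\in P_i$ has length $(x-x_i)r(e)$. In particular, $P_0$ and $P_1$ are disjoint.

\begin{lemma}\label{L:forest}
At least one of $P_0$ and $P_1$ is a forest.
\end{lemma}
\begin{proof}
The components of the complement of $P_i$ partition the cylinders of $Y$ into \emph{$i$-blocks}. By (K3), the surface obtained by collapsing $P_i$ lies in a two-dimensional invariant subvariety. So its components are Veech surfaces with commensurable Veech groups.

These components therefore have a common trace field $F_i$. The degree of $F_i$ is at most the genus of each component, and $F_i$ contains the ratios of circumferences on each component \cite{KS}. The total genus is at most $d$, while all the circumferences together span a $d$-dimensional space by Lemma \ref{L:wall}. Hence the circumferences in each $i$-block span a line over $F_i$, and the lines of distinct $i$-blocks are independent.

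Form the bipartite graph whose vertices are the $0$-blocks and the $1$-blocks, with an edge for each nonempty intersection $Q$. We claim that it is a forest. View $Q$ as a $2$-chain, and write $\partial Q=\partial_0+\partial_1$ with $\partial_i$ supported on $P_i$. The holonomy of $\partial Q$ vanishes for all $x$, so $r(\partial_0)=0$.

By Lemma \ref{L:relations}, the boundary of $\partial_0$ has coefficients proportional to $w_j$ on each group. It also has degree zero on each group. So $\partial_0$ is a cycle. Its holonomy is zero and each $\cM_\nu$ has rank one, so it is null-homologous by Lemma \ref{L:AP}.

It follows that the indicator function of $Q$ is the sum of a function constant on $0$-blocks and a function constant on $1$-blocks. Such a sum has alternating sum zero around every cycle of the bipartite graph. So no cycle contains $Q$, which proves the claim.

Taking a leaf, we may assume by symmetry that some $0$-block is contained in a $1$-block. Then $F_0\subseteq F_1$. Two cylinders in the same $0$-block now have circumferences on the same line over $F_1$, so they lie in the same $1$-block. A saddle connection between two different $1$-blocks would thus lie in $P_0\cap P_1$, so there is none.

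A cycle in $P_1$ would have zero holonomy. It would be null-homologous, and so it would contain a saddle connection between two different $1$-blocks. Hence $P_1$ is a forest.
\end{proof}

Let $P$ be whichever of the two sets is a forest. Reinsert $R$ in $Y$ and rotate it, obtaining walls $Y^{(n)}$ of $\cM$.

\begin{lemma}\label{L:loops}
The forest $P$ consists of one spanning tree on each group. For every $n$, the set $\{e_n:e\in P\}$ is a facet of the wall $Y^{(n)}$, and it consists of $d$ loops that are independent in homology.
\end{lemma}
\begin{proof}
The polytope of $Y^{(n)}$ is a polygon, and $R$ is one of its sides. At one endpoint of this side, the saddle connections that vanish are exactly those of $R$ and $P$. The other side at that vertex is a facet $R'$ made of edges of $P$.

By Proposition \ref{P:boundary}, the closed cycles in $R'$ span a $d$-dimensional space. On the other hand, $P$ has at most $\sum_G(|G|-1)=d$ edges. So $R'$ consists of all the edges of $P$, there are exactly $d$ of them, and they are independent loops.
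\end{proof}

The complement of a set of homologically independent loops is connected. We now replace $R$ by one of the facets in Lemma \ref{L:loops} and repeat the construction of $Y$ and $P$. So we may assume that $X'$ is connected of genus $d$ and that $R$ consists of $d$ independent loops.

By Lemma \ref{L:AP}, the values of $\xi$ on these loops are independent over $\bQ$. Each component of $R$ is a planar rose, so the two sides of a loop belong to different curves $\delta_j$. We say that the loop \emph{borders} the two corresponding points. If it borders $j$, then its length appears in exactly one of the $2w_j$ values $f_j(u)$. Every point is bordered by some loop.

The speeds span $K$, and hence so do the numbers $r(e)$ for $e\in P$. There are no still points, so
\begin{equation}\label{E:count}
\sum_j(w_j-1)=2d-2.
\end{equation}

The saddle connections in a facet are proportional as functionals on $T$. So, by Lemma \ref{L:loops}, the ratio $\xi(e_n)/r(e)$ does not depend on $e\in P$. By \eqref{E:slide}, there is a periodic sequence $\tau(n)$ such that
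\begin{equation}\label{E:key}
f_j(s+n)+f_k(s'+n)=\tau(n)\,r(e)
\end{equation}
for all $n\in\bZ$ and every edge $e\in P$, where $e$ runs from prong $s$ at $j$ to prong $s'$ at $k$.

\begin{lemma}\label{L:Fourier}
We have $\tau(n+4)=\tau(n)$ for all $n$.
\end{lemma}
\begin{proof}
For a periodic sequence $f$ and a root of unity $\eta$, let $\hat f(\eta)$ be the mean of $\eta^nf(n)$. Equation \eqref{E:key} gives
\begin{equation}\label{E:hat}
\eta^{-s}\hat f_j(\eta)+\eta^{-s'}\hat f_k(\eta)=\hat\tau(\eta)\,r(e).
\end{equation}
Note that $\hat f_j(\eta)=0$ unless $\eta^{2w_j}=1$.

Suppose that $\eta$ has order $M\ge3$ and that $\hat\tau(\eta)\ne0$. By \eqref{E:hat}, the span of the numbers $\hat f_j(\eta)$ over $\bQ(\eta)$ contains $\hat\tau(\eta)K(\eta)$. Since $K$ is real, $K\cap\bQ(\eta)$ has degree at most $\varphi(M)/2$, where $\varphi$ is Euler's function. So $[K(\eta):\bQ(\eta)]\ge2d/\varphi(M)$, and therefore
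\begin{equation}\label{E:many}
\#\{j: M\text{ divides }2w_j\}\ \ge\ 2d/\varphi(M).
\end{equation}
Let $w$ be the order of $\eta^2$, so that $M$ divides $2w_j$ exactly when $w$ divides $w_j$. We must show that $w\le2$.

If $w\ge3$ is odd, then $\varphi(M)=\varphi(w)\le w-1$. Now \eqref{E:many} gives $\sum(w_j-1)\ge2d$, contradicting \eqref{E:count}.

Suppose that $w\ge4$ is even. Then $M=2w$ and $\varphi(M)\le w$, so $w$ divides at least $2d/w$ of the $w_j$. We claim that at least $d$ of the $w_j$ are even. If $\hat\tau(i)\ne0$, this is \eqref{E:many} with $M=4$.

So assume that $\hat\tau(i)=0$. By \eqref{E:hat}, $\hat f_j(i)$ vanishes at both or neither of the endpoints of each edge of $P$. The lengths of the loops are real and independent over $\bQ$, so $\hat f_j(i)\ne0$ exactly when $w_j$ is even. Hence the parity of $w_j$ is constant on each group. Equation \eqref{E:hat} for $\eta$ shows that each group contains a point with $w\mid w_j$. So all the $w_j$ are even, and the claim holds.

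We conclude that
\[
\sum_j(w_j-1)\ \ge\ d+(w-2)\frac{2d}{w}\ \ge\ 2d,
\]
which again contradicts \eqref{E:count}.
\end{proof}

\begin{lemma}\label{L:simple}
Every special point of $X'$ has $w_j\le2$.
\end{lemma}
\begin{proof}
Suppose first that $j$ is not a leaf of $P$. Choose a loop that borders $j$, and then a neighbor $k$ of $j$ in $P$ that this loop does not border. On the left side of \eqref{E:key} for the edge joining $j$ and $k$, the coefficient of the length of the loop is the indicator function of one residue class modulo $2w_j$. By Lemma \ref{L:Fourier} it has period four, so $w_j\le2$.

If $j$ is a leaf, then its neighbor $k$ is not a leaf, because groups have at least three points. So $f_k$ has period four. By \eqref{E:key}, $f_j$ has period four as well, and the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tool}]
Let $m$ be the number of groups. Each has $q+1\ge3$ points, and $d=mq$. By \eqref{E:count} and Lemma \ref{L:simple}, $2mq-2\le m(q+1)$, i.e., $m(q-1)\le2$. Since $d\ge3$, the pair $(m,q)$ is $(2,2)$ or $(1,3)$. In both cases the inequality is an equality, so every $w_j$ is $2$.

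By Lemma \ref{L:trees}(a), each vertex of $\Gamma$ has degree three and meets both classes. So $B$ is a path, and so is each component of $A$.

Let $L_A$ and $L_B$ be the Laplacians of the two forests, with edge weights $c_e$. They are symmetric rational matrices. By \eqref{E:eigen}, the Galois conjugates of the vector $(r_j)$ are common eigenvectors, with irrational eigenvalues. By Lemma \ref{L:relations}, these conjugates span the space of functions that sum to zero on each group. So $L_A$ and $L_B$ commute on that space, and neither has a rational eigenvalue on it.

\medskip
\noindent\emph{Case 1: $(m,q)=(2,2)$.} By Lemma \ref{L:trees}(c), all six points have the same total weight $c>0$ on the edges of $B$ that lead to the other group. Consider a maximal subpath of $B$ made of such edges. Its first edge has weight $c$, so it has no second edge. These edges therefore form a perfect matching between the two groups.

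The two remaining edges of $B$ lie inside groups. They do not lie in the same group, since $B$ has no vertex of degree three. So a group $G$ contains exactly one edge $jk$ of $B$.

Consider the functions supported on $G$ with sum zero. The compression of $L_B$ to this space is $c$ times the identity plus an operator of rank one, whose image is spanned by $\mathbf 1_j-\mathbf 1_k$. The compression commutes with $L_A$. Hence $\mathbf 1_j-\mathbf 1_k$ is an eigenvector of $L_A$ with a rational eigenvalue, which is a contradiction.

\medskip
\noindent\emph{Case 2: $(m,q)=(1,3)$.} Both Laplacians annihilate the constants, so they commute on all functions and $L_AL_B$ is symmetric. Label the points so that $A$ is the path $1,2,3,4$, with weights $a_1,a_2,a_3$. The ends of $B$ are the points $2$ and $3$.

If $B$ is the path $2,1,4,3$, then $(L_AL_B)_{13}=0$ and $(L_AL_B)_{31}>0$. This is impossible, so $B$ is the path $2,4,1,3$. After a rational rescaling, its weights are $b,1,b'$. Symmetry of $L_AL_B$ in the positions $(1,2)$, $(3,4)$, and $(1,4)$ gives
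\[
a_2b'=a_1(1+b'-b),\qquad a_2b=a_3(1+b-b'),\qquad a_1(b-1)=a_3(b'-1).
\]
Eliminating the $a_i$ yields
\[
(b-b')\bigl(bb'+(b-1)(b'-1)\bigr)=0.
\]
The third equation shows that $(b-1)(b'-1)\ge0$, so $b=b'$. But then $(-1,1,1,-1)$ is an eigenvector of $L_B$ with the rational eigenvalue $2b$. This contradiction shows that $d\le2$.
\end{proof}

\end{document}
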